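\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\dicut}{\textsf{Max-DICUT}}
\newcommand{\mcut}{\textsf{Max-CUT}}
\newcommand{\mv}{\mathsf{maxval}}
\newcommand{\acc}{\mathsf{acc}}
\newcommand{\Gc}{\Gamma_{\mathrm{cut}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Streaming Algorithms for Maximum Directed Cut\\ at and beyond Ratio $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Saxena, Singer, Sudan and Velusamy showed that one pass and sublinear space suffice to $(1/2-\epsilon)$-approximate the maximum directed cut value of a bounded-degree graph, and the degree bound has since been removed. Ratio $1/2+\epsilon$ needs linear space for every fixed $\epsilon>0$. We settle the threshold itself. We give a single-pass algorithm for arbitrary $n$-vertex graphs in adversarial order that achieves ratio $1/2$, with no $\epsilon$, using $O(n/2^{(\log n)^{1/80}})$ bits. We also prove that ratio $1/2$ requires $n/2^{(\log n)^{1-c}}$ bits for a constant $c>0$. The algorithm in fact passes the threshold: it achieves ratio $1/2+\Omega((\log\log n)^{-72})$ using $O(n/\log n)$ bits, and it does the same for undirected maximum cut.

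The algorithm combines two estimators. One solves a linear system in the vertex biases, and succeeds unless the graph is nearly bipartite. The other uses random walks that move forward in the stream to certify that a nearly bipartite graph has a cut of value noticeably above $1/2$.
\end{abstract}

\section{Introduction}

We remove the loss of $\epsilon$ from the known single-pass, sublinear-space approximations for the maximum directed cut problem (\dicut), and we determine the form of the space needed to do so. We first recall the problem and earlier work, and then state the results.

\subsection{The \dicut\ Problem and its Threshold}

For a directed graph $G$, let $\mv_G$ be the largest fraction of edges that go from a vertex set to its complement. An $\alpha$-approximation is a number between $\alpha\cdot\mv_G$ and $\mv_G$. A single-pass algorithm reads the edges once, in adversarial order, and must output such a number with probability at least $9/10$. Space is measured in bits.

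\dicut\ is the main test case for streaming constraint satisfaction problems (CSPs). For every CSP, the integrality ratio of the basic linear program is a threshold. Every fixed ratio below it is achievable in sublinear space \cite{ABF26}, and every fixed ratio above it needs linear space \cite{FMW26,STV26}. For \dicut\ the threshold is $1/2$. These theorems do not say what happens at the threshold.

\subsection{Streaming Algorithms for \dicut}

Logarithmic space gives ratio $4/9-\epsilon$ \cite{CGV20}, improving on \cite{GVV17}, and $\tilde O(\sqrt n)$ space gives ratio $0.485$ \cite{SSSV23}. Saxena, Singer, Sudan and Velusamy \cite{SSSV25} reached $1/2-\epsilon$ in $n^{1-\Omega(1)}$ space on bounded-degree graphs, by simulating a local algorithm of \cite{BFNS15,CLS17}. Velusamy \cite{Vel26} removed the degree bound using two passes. Azarmehr, Behnezhad, Ferrante and Saneian \cite{ABFS26} removed it using one, and Azarmehr, Behnezhad and Ferrante \cite{ABF26} extended this to all CSPs. In all these algorithms the saving in the exponent vanishes as $\epsilon\to0$.

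In the other direction, Kapralov and Krachun \cite{KK19} showed that ratio $1/2+\epsilon$ needs $\Omega(n/2^{\mathrm{poly}(1/\epsilon)})$ space. This holds already for \mcut, which reduces to \dicut\ by taking each edge in both directions. Table~\ref{tab} summarizes the algorithms.

\begin{table}[h]
\centering
\begin{tabular}{c|c|c|c}
\textbf{Citation}&\textbf{Ratio}&\textbf{Space}&\textbf{Degree bound?}\\\hline
Folklore&$1-\epsilon$&$O(n\log n)$&No\\
\cite{CGV20}&$4/9-\epsilon$&$O(\log n)$&No\\
\cite{SSSV23}&$0.485$&$\tilde O(\sqrt n)$&No\\
\cite{SSSV25}&$1/2-\epsilon$&$n^{1-\Omega_{\epsilon,D}(1)}$&Yes, $D$\\
\cite{ABFS26,ABF26}&$1/2-\epsilon$&$n^{1-\Omega_\epsilon(1)}$&No\\
This work&$1/2$&$O(n/2^{(\log n)^{1/80}})$&No\\
This work&$1/2+\Omega((\log\log n)^{-72})$&$O(n/\log n)$&No
\end{tabular}
\caption{Single-pass algorithms for \dicut\ on adversarially ordered streams.}\label{tab}
\end{table}

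\subsection{Our Results}

As in \cite{SSSV25}, graphs may have parallel edges. We assume $n^{O(1)}$ edges and $n$ sufficiently large. Logarithms are to base $2$.

\paragraph{Ratio exactly $1/2$.} The threshold ratio is attained in sublinear space.

\begin{theorem}[Algorithm at the threshold]\label{thm:half}
There is a single-pass algorithm that $1/2$-approximates the \dicut\ value of every $n$-vertex graph using $O(n/2^{(\log n)^{1/80}})$ space.
\end{theorem}

\paragraph{Ratios above $1/2$.} Theorem~\ref{thm:half} is one end of a trade-off.

\begin{theorem}[Algorithm beyond the threshold]\label{thm:beyond}
For every even integer $L$ with $\log\log n\le L\le(\log n)^{1/80}$, there is a single-pass algorithm that $(1/2+L^{-72})$-approximates the \dicut\ value of every $n$-vertex graph using $O(n/2^L)$ space. The same holds for \mcut.
\end{theorem}

In this range, ratio $1/2+\epsilon$ therefore takes $O(n/2^{(1/\epsilon)^{\Omega(1)}})$ space. So the exponential dependence on $1/\epsilon$ in the bound of \cite{KK19} cannot be avoided.

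\paragraph{A lower bound at the threshold.} The saving in Theorem~\ref{thm:half} cannot be made polynomial in $n$, or even $2^{(\log n)^{1-o(1)}}$.

\begin{theorem}[Lower bound at the threshold]\label{thm:lb}
There is a constant $c>0$ such that every single-pass algorithm that $1/2$-approximates the \dicut\ value uses at least $n/2^{(\log n)^{1-c}}$ space, even on graphs of maximum degree $\log n$.
\end{theorem}

Thus the best saving over linear space at ratio $1/2$ is $2^{(\log n)^a}$, with $a$ bounded away from both $0$ and $1$. We do not determine $a$.

\section{Our techniques}

\paragraph{Reducing to nearly bipartite graphs.} We replace the local algorithm of \cite{BFNS15,CLS17} by one linear system. Its solution is a fractional cut, and the value of this cut can be estimated to error $\epsilon$ from walks of length $\mathrm{poly}(1/\epsilon)$. We can therefore afford $\epsilon=(\log n)^{-\Omega(1)}$. The guarantee also has slack. It beats ratio $1/2$ unless $\mv_G$ is close to $1/2$ and the underlying undirected graph is nearly bipartite. In that case it is enough to certify that $\mv_G$ exceeds $1/4$ by a small amount.

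\paragraph{Nearly bipartite graphs (Theorems~\ref{thm:half} and~\ref{thm:beyond}).} A walk whose edges arrive in increasing time order can be followed in one pass. We define such a walk with $L$ steps, and ask how many starting points lead to a typical endpoint.

If there are few, some step failed to spread the walk. The square roots of the walk distributions, signed by parity, then give a vector solution for \mcut\ with advantage $1/\mathrm{poly}(L)$. If there are many, a sparse sample of starting points reaches almost every vertex. We then try all assignments to the sample, and test each one on a small random part of the graph.

Growing components along the stream appears in \cite{KK19}, as a protocol for their hard distribution. Parities of random walks are used to test bipartiteness in \cite{GR99}. Trying all assignments to a sample goes back to \cite{GGR98}; see \cite{BDV18} for dense streams. Our rounding follows \cite{CW04}, and we handle large degrees by the two-tier sampling of \cite{ABF26}.

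\paragraph{The lower bound (Theorem~\ref{thm:lb}).} We mark some vertices of a regular graph, and marked vertices receive a small bias. We construct two marked graphs with different values whose marks look the same at any fewer than $t$ nearby positions. Matching moments in this way is familiar from \cite{LW16,WY16}. We then transform one graph into the other by small changes, each hidden by a parity of $t$ bits, as in Boolean Hidden Hypermatching \cite{GKKRW07,VY11}. The main point is that this loses only a factor $2^{\mathrm{poly}(t)}$, so $t$ can be a power of $\log n$.

\subsection{Future directions}

The main open problem is the exact exponent of $\log n$ in the saving. We have not optimized it in either bound. Our algorithm also takes $2^{o(n)}$ time after the pass, and we do not obtain polynomial time. Finally, one can ask which other CSPs attain their threshold ratio in sublinear space.

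\subsection*{Outline}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:reduce} derives Theorems~\ref{thm:half} and~\ref{thm:beyond} from two estimators, which are built in Sections~\ref{sec:linear} and~\ref{sec:test}. Section~\ref{sec:lb} proves Theorem~\ref{thm:lb}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs}

Let $G$ have $m$ edges and no loops, and let $V$ be its set of nonisolated vertices. Write $d_v$ for the total degree of $v$, and $\beta_v=(\mathsf{outdeg}(v)-\mathsf{indeg}(v))/d_v$ for its \emph{bias}. Put $\pi_v=d_v/2m$ and $\ip fg=\sum_v\pi_vf_vg_v$. Let $P$ be the random walk operator of the underlying undirected graph. We write $\E_{uv}$ for the mean over a uniform edge with its ends in random order, so $\ip f{Pg}=\E_{uv}f_ug_v$.

Given $z\in[-1,1]^V$, put each $v$ on the source side independently with probability $(1+z_v)/2$. The expected value of the cut is $(1+\Phi(z))/4$, where
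\[
\Phi(z)=2\ip\beta z-\ip z{Pz}.
\]
For $y\in\{\pm1\}^V$, let $\lambda(y)$ be the fraction of edges with $y_u=y_v$. The cut $y$ has value $(1+\ip\beta y-\lambda(y))/2$. With maxima over $[-1,1]^V$, define
\[
\Gamma=\max_z\Phi(z)=4\,\mv_G-1,\qquad \Gc=\max_z\bigl(-\ip z{Pz}\bigr).
\]
Comparing $z$ with $-z$ shows that $0\le\Gc\le\Gamma$.

\subsection{Probability}

\begin{lemma}[Sampling a sum]\label{lem:sample}
Consider independent coins and a finite family of terms. Term $\omega$ has a weight $w_\omega\ge0$, a value $f_\omega\in[-1,1]$, and at most $r$ coins, which all succeed with probability $p_\omega\ge p_*$. Suppose the total weight is at most $2$, and the terms using any one coin weigh at most $\iota$. Add up $w_\omega f_\omega/p_\omega$ over the terms whose coins all succeed. The result has mean $\sum_\omega w_\omega f_\omega$, and deviates from it by more than $\xi$ with probability at most $2\exp(-\xi^2p_*^2/(r\iota))$.
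\end{lemma}

\begin{proof}
If the terms using coin $j$ weigh $\iota_j$, changing that coin changes the result by at most $\iota_j/p_*$. Since $\sum_j\iota_j^2\le2r\iota$, McDiarmid's inequality gives the bound.
\end{proof}

We also use the level-$k$ inequality \cite{KKL88,GKKRW07}. There is an absolute constant $C_0$ such that, if $\mathcal A\subseteq\{0,1\}^N$ has density at least $2^{-r}$ and $1\le k\le r$, then
\begin{equation}\label{eq:level}
\sum_{|I|=k}\Bigl(\E_{x\in\mathcal A}(-1)^{\sum_{i\in I}x_i}\Bigr)^2\le(C_0r/k)^k.
\end{equation}

\section{Algorithms from two estimators}\label{sec:reduce}

Fix $L$ as in Theorem~\ref{thm:beyond}. Through Section~\ref{sec:test} we use
\[
\delta=L^{-72},\qquad R=L^2,\qquad Z=L^L,\qquad q=Z^{-4}.
\]
Every fixed power of $L$ or of $\log n$ is $Z^{o(1)}$, and $Z^{L^{74}}=n^{o(1)}$. A procedure uses \emph{small space} if it uses $O(nZ^{-1/2})$ bits with probability $1-o(1)$.

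\subsection{Preprocessing}

If the input has at most $n/Z$ edges, we store it and solve the problem exactly. Otherwise we run a copy of the algorithm for each power of two $\hat m\le n^{O(1)}$, and abort any copy that exceeds its space budget. At the end we use the copy for which the number of edges lies in $[\hat m,2\hat m)$. The total space is $O(nZ^{-1/2}\log n)=O(n/2^L)$.

Each copy keeps each edge independently with probability $\min(1,nL^{146}/\hat m)$. By a Chernoff bound and a union bound, with probability $1-o(1)$ this changes the value of every cut by $O(L^{-73})=o(\delta)$. Each kept edge is then repeated $R$ times, which changes no cut value. From now on $G$ is the resulting graph. It satisfies
\[
n/Z\le m\le nL^{149}\qquad\text{and}\qquad d_v\ge R\ \text{ for all }v\in V.
\]

\subsection{Sampling edges together with degrees}

Sample each edge with probability $q$. Call a vertex \emph{heavy} if at least $Z$ of its edges are sampled, and \emph{light} otherwise. For heavy $v$, let $\tilde d_v$ be its sampled degree divided by $q$, and let $\tilde\beta_v$ be its bias in the sample. For light $v$, put $\tilde d_v=d_v$ and $\tilde\beta_v=\beta_v$. By Chernoff bounds, with probability $1-o(1)$ all light vertices have $d_v\le2Z^5$, and all vertices have
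\[
\tilde d_v=(1\pm Z^{-1/3})\,d_v,\qquad \tilde\beta_v=\beta_v\pm O(Z^{-1/3}).
\]
We condition on such a sample.

Also give each vertex and each edge a fresh coin with success probability $q$, listing the successful vertices before the pass. Store every edge whose coin, or the coin of one of whose ends, succeeds. This takes small space. The \emph{coins of $e$} are the coins of its light ends, or its own coin if both ends are heavy. If the coins of $e$ succeed, then after the pass we know $e$ and the values $\tilde d,\tilde\beta$ at both its ends. Each coin is a coin of at most $2Z^5$ edges.

\subsection{The two estimators}

\begin{proposition}[Linear-system estimator]\label{prop:linear}
One pass and small space suffice to compute a number $\Gamma_1$ such that, with probability $1-o(1)$, every $y\in\{\pm1\}^V$ satisfies
\[
\tfrac43\ip\beta y-\lambda(y)-o(\delta)\le\Gamma_1\le\Gamma+o(\delta).
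\]
\end{proposition}

\begin{proposition}[Near-bipartiteness test]\label{prop:test}
There is a single-pass, small-space test with the following guarantees, each holding with probability at least $0.98$. It accepts if some $y$ has $\lambda(y)\le L^{-70}$. It rejects if $\Gc\le L^{-35}$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:half} and~\ref{thm:beyond}]
Let $\Gamma_2=L^{-35}$ if the test accepts, and $\Gamma_2=0$ otherwise. Output $(1+\hat\Gamma)/4$, where $\hat\Gamma=\max\{0,\Gamma_1-\delta,\Gamma_2-\delta\}$. Suppose the preprocessing and both estimators succeed. Then $\Gamma_1,\Gamma_2\le\Gamma+o(\delta)$. Since every graph has value at least $1/4$, the output is at most the value of the input.

Let $y$ be optimal for $G$. Put $\lambda=\lambda(y)$ and $g=\ip\beta y-\lambda=2\,\mv_G-1$. We claim that $\hat\Gamma\ge g+5\delta$.
\begin{itemize}
\item If $g\le-5\delta$, this holds because $\hat\Gamma\ge0$.
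\item If $g+\lambda\ge21\delta$, then $\Gamma_1-\delta\ge g+(g+\lambda)/3-2\delta\ge g+5\delta$.
\item Otherwise $g<21\delta$ and $\lambda<26\delta\le L^{-70}$. The test accepts, and $\Gamma_2-\delta\ge26\delta$.
\end{itemize}
So the output is at least $\mv_G/2+5\delta/4$, which is at least $1/2+\delta$ times the value of the input. For \mcut, take each edge in both directions and double the output. For Theorem~\ref{thm:half}, take $L$ as large as allowed.
\end{proof}

\section{Single-pass estimator from a linear system}\label{sec:linear}

\begin{lemma}\label{lem:system}
Let $\beta\in[-1,1]^V$ be arbitrary, define $\Phi$ using this $\beta$, and let $\eta>0$. The system
\begin{equation}\label{eq:system}
(1+|\beta_u|+\eta)\,w_u+(Pw)_u=\beta_u\qquad(u\in V)
\end{equation}
has a unique solution, which lies in $[-1,1]^V$. For every $y\in\{\pm1\}^V$ it satisfies
\[
\Phi(w)\ge\tfrac43\ip\beta y-\lambda(y)-2\eta.
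\]
\end{lemma}

\begin{proof}
The system is strictly diagonally dominant. At a vertex maximizing $|w_u|$ it gives $(|\beta_u|+\eta)|w_u|\le|\beta_u|$, so $\|w\|_\infty\le1$.

For an edge $uv$, put $Q=w_u^2+w_uw_v+w_v^2$. Then $Q\ge\frac34(w_u+w_v)^2$ and $Q\ge\frac34\max(w_u^2,w_v^2)$. For every $f$ we have $\ip{(I+P)w}f=\frac12\E_{uv}(w_u+w_v)(f_u+f_v)$. Pairing \eqref{eq:system} with $w$ therefore gives
\begin{equation}\label{eq:phi}
\Phi(w)\ge\E_{uv}Q+2\ip{|\beta|}{w^2}.
\end{equation}

Write $\beta_u=\sigma_u|\beta_u|$ with $\sigma_u\in\{\pm1\}$. Put $h_u=\min(|w_u|,2/7)$ and $f_u=y_u+\sigma_uh_u$. Every $a\in[0,1]$ satisfies $a\le\frac32a^2+\min(a,2/7)(1-a)$. This is clear for $a\le2/7$, and otherwise it is a quadratic inequality with negative discriminant. Hence
\[
(\sigma_u-w_u)f_u\ge\sigma_uy_u-|w_u|+h_u(1-|w_u|)\ge\sigma_uy_u-\tfrac32w_u^2.
\]
Multiply by $|\beta_u|$, use $|\beta_u|(\sigma_u-w_u)=((I+P)w)_u+\eta w_u$, and average over $\pi$:
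\[
\ip\beta y\le\tfrac12\E_{uv}(w_u+w_v)(f_u+f_v)+\tfrac32\ip{|\beta|}{w^2}+\tfrac97\eta.
\]

If $y_u\ne y_v$, the contribution of $uv$ is at most $\frac12|w_u+w_v|(|w_u|+|w_v|)$. This equals $\frac12(w_u+w_v)^2$ or $\frac12|w_u^2-w_v^2|$, so it is at most $\frac23Q$. If $y_u=y_v$, the contribution is at most $\frac97|w_u+w_v|$. This is at most $\frac34(1+Q)$, because $1+Q\ge\sqrt3\,|w_u+w_v|$ and $\frac34\sqrt3>\frac97$. With \eqref{eq:phi} we obtain $\ip\beta y\le\frac34(\lambda(y)+\Phi(w))+\frac97\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Apply Lemma~\ref{lem:system} to $\tilde\beta$ with $\eta=L^{-73}$, and write $\tilde\Phi$ for the corresponding form. Since $\|\tilde\beta-\beta\|_\infty=o(\delta)$, it suffices to estimate $\tilde\Phi(w)$ within $o(\delta)$.

Put $a_v=1/(1+|\tilde\beta_v|+\eta)$, so that $w=a\tilde\beta-aPw$ with pointwise products. Let $t=L^{74}$ and $w'=\sum_{j<t}(-aP)^j(a\tilde\beta)$. Then $\|w-w'\|_\infty\le(1+\eta)^{-t}=o(\delta)$. By reversibility, $\tilde\Phi(w')$ is a signed sum of $O(t^2)$ expectations
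\[
\E\prod_{i=0}^{\ell}f_i(\tilde\beta_{v_i}),\qquad1\le\ell\le2t.
\]
Here $v_0,\dots,v_\ell$ is a stationary walk, and the $f_i$ are explicit functions bounded by $1$.

We estimate each expectation by Lemma~\ref{lem:sample}. The terms are the walks of length $\ell$, with the coins of their edges. A walk has weight $\frac1{2m}\prod_{0<i<\ell}1/\tilde d_{v_i}$, which is its probability up to a factor $1\pm O(tZ^{-1/3})$. The walks through a given edge weigh at most $2\ell/m$, so we may take $\iota=Z^6/m=n^{-1+o(1)}$. Also $p_*\ge q^{2\ell+1}=n^{-o(1)}$. Hence each estimate has error $O(tZ^{-1/3})$, except with probability $\exp(-n^{1-o(1)})$. The total error is $o(\delta)$.
\end{proof}

\section{Adversarial-ordering, $o(n)$-space, single-pass test for near-bipartiteness}\label{sec:test}

This section proves Proposition~\ref{prop:test}. Edge directions play no role. Put
\[
\Delta=L^{50},\qquad F=\Delta^L=Z^{50},\qquad \kappa_0=10^{-4},
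\]
and let $D$ be the least power of two with $D\ge RF$.

\subsection{A walk that respects the stream order}

A \emph{half-edge} $g$ is an edge together with one of its ends, and $\bar g$ is the opposite half-edge. The \emph{rank} of $g$ is the number of later edges at its vertex. Its \emph{size} $s(g)$ is the largest power of two that is at most $\min\{D,\max\{1,\mathrm{rank}(g)/R\}\}$. At each vertex, the ranks of size $s$ form an interval. Starting from its low end, cut this interval into \emph{blocks} of $s$ consecutive ranks. Only the highest nonempty block at a vertex can be incomplete.

Let $A(g,h)=1/s$ if $g$ and $h$ are at the same vertex, both have size $s$, and $h$ lies in the block just above that of $g$. Otherwise let $A(g,h)=0$. If $A(g,h)>0$, then $h$ arrives before $g$, by fewer than $2s$ places at their vertex.

All row and column sums of $A$ are at most $1$. The row of $g$ sums to $1$ unless its block is the highest of its size or one of the two highest at its vertex. Sizes at $v$ are at most $d_v/R$, so there are at most $4d_v/R$ such half-edges at $v$.

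The \emph{backward walk} from $g_0$ draws $h_j$ from $A(g_j,\cdot)$ and sets $g_{j+1}=\bar h_j$, for $j=0,1,\dots$. It dies with the missing probability. Let $\mu_k(g,a)$ be the probability that the walk from $g$ has $h_k=a$. We call $a$ a \emph{source}, and put
\[
N_k(v,a)=\frac1{d_v}\sum_{g\text{ at }v}\mu_k(g,a).
\]
We use three facts.
\begin{itemize}
\item[(W1)] The row and column sums of $\mu_k$ are at most $1$. If $g_0$ is uniform, each $g_j$ and each $h_j$ takes any given value with probability at most $1/2m$. Hence the walk reaches $h_L$ with probability at least $1-4(L+1)/R=1-o(1)$.
\item[(W2)] $\mu_k(g,a)\le1/s(g)$. Indeed, $\mu_k$ is $A$ times a matrix with column sums at most $1$.
\item[(W3)] $\mu_k(g,a)\le(d_v/s(g))N_k(v,a)$ for $g$ at $v$. Indeed, if row $g$ is nonzero, then its block is complete and all rows of that block are equal.
\end{itemize}
Call $(g,a)$ \emph{concentrated} if $\mu_L(g,a)\ge1/F$, and \emph{spread} otherwise. Let $\kappa$ be the probability that the walk from a uniform $g_0$ reaches $h_L$ and $(g_0,h_L)$ is concentrated.

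\subsection{Concentrated walks}

Define vectors indexed by sources, and their correlation:
\[
X_v=\frac1{L+1}\sum_{k=0}^L(-1)^k\sqrt{N_k(v,\cdot)},\qquad S=-\E_{uv}\,X_u\cdot X_v.
\]

\begin{lemma}\label{lem:conc}
Always $\Gc\ge S/L-e^{-\Omega(L)}$. If $\kappa\ge\kappa_0$ and some $y$ has $\lambda(y)\le L^{-70}$, then $S\ge L^{-32}$.
\end{lemma}

\begin{proof}
Each $X_v$ has norm at most $1$. Project these vectors on a standard Gaussian vector, and truncate the projections to $[-\sqrt L,\sqrt L]$. Truncation changes each expected product by $e^{-\Omega(L)}$. Dividing the projections by $\sqrt L$ proves the first claim.

For the second claim, put $O_{k,k'}=\E_{uv}\sum_a\sqrt{N_k(u,a)N_{k'}(v,a)}\in[0,1]$. Then
\begin{equation}\label{eq:S}
S\ge\frac1{(L+1)^2}\sum_{k<L}O_{k,k+1}-\max_{k\equiv k'\ (\mathrm{mod}\ 2)}O_{k,k'}.
\end{equation}

\emph{Equal parities.} Let $\lambda=\lambda(y)$, and write $y_a$ for the value of $y$ at the vertex of $a$. Let $b_k(v)$ be the sum of $N_k(v,a)$ over the sources with $y_a\ne(-1)^ky_v$. A walk to such a source crosses an edge not cut by $y$. So $\sum_v\pi_vb_k(v)\le L\lambda$ by (W1).

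If $y_u\ne y_v$ and $k\equiv k'$, every source is counted by $b_k(u)$ or by $b_{k'}(v)$. By Cauchy--Schwarz, the sum over $a$ for this edge is at most $\sqrt{b_k(u)}+\sqrt{b_{k'}(v)}$. Therefore $O_{k,k'}\le\lambda+2\sqrt{L\lambda}\le L^{-34}$.

\emph{Opposite parities.} Run the walk from a uniform $g_0$ to $a=h_L$, and put $\rho_j=\mu_{L-j}(g_j,a)$. If $(g_0,a)$ is concentrated, then $\rho_0\ge\Delta^{-L}$, while $\rho_L\le1$. So some $j<L$ has $\rho_j\ge\rho_{j+1}/\Delta$.

We first discard two rare events for each $j\le L$.
\begin{itemize}
\item $s(g_j)=D$ and $(g_0,a)$ is concentrated. At most $F$ sources are concentrated with $g_0$. Given $g_0,\dots,g_j$, each has probability at most $1/D$ by (W2). So this event has probability at most $1/R$.
\item $s(g_j)<\min\{D,d/R^2\}$, where $d$ is the degree of the vertex of $g_j$. Then $g_j$ has rank below $2Rs(g_j)<2d/R$. By (W1), this has probability at most $3/R$.
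\end{itemize}
Outside these events, (W3) holds with factor $R^2$ at every $g_j$.

Now fix $j$, put $k=L-j-1$, and condition on $g_j$ and $h_j$. Let $v$ be their vertex and let $u$ be the vertex of $g_{j+1}$. The source equals $a$ with probability $\mu_k(g_{j+1},a)$. If $\rho_j\ge\rho_{j+1}/\Delta$ for this $a$, and the discarded events do not occur, then
\[
\mu_k(g_{j+1},a)\le\sqrt{\Delta\,\mu_k(g_{j+1},a)\,\mu_{k+1}(g_j,a)}\le\sqrt\Delta\,R^2\sqrt{N_k(u,a)N_{k+1}(v,a)}.
\]
Sum over $a$, average over $h_j$ using (W1), and sum over $j$. This gives
\[
\kappa\le4(L+1)/R+L^{29}\sum_{k<L}O_{k,k+1}.
\]
So \eqref{eq:S} gives $S\ge\Omega(L^{-31})-L^{-34}\ge L^{-32}$.
\end{proof}

\begin{lemma}\label{lem:estS}
One pass and small space suffice to estimate $S$ and $\kappa$ within $O(Z^{-1/3})$, with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Give each source a coin with success probability $n^{-1/10}$. From each successful source $a$, record the next $2D$ half-edges at its vertex. Repeat from their opposites, for $L+1$ rounds in all. This only looks forward in the stream. It records $(2D)^{O(L)}=n^{o(1)}$ half-edges per source, and counting later edges gives their ranks. So we learn $\mu_k(g,a)$ for all $g$ and all $k\le L$, in small space overall.

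The number $\kappa$ is the average over sources of a quantity in $[0,1]$ that we can now compute, so Lemma~\ref{lem:sample} applies directly.

For $S$, take one term for each edge $e=\{u,v\}$, source $a$ and pair $k,k'$. It uses the coins of $e$ and of $a$, and has value $(-1)^{k+k'+1}$. Its weight is $\sqrt{N_k(u,a)N_{k'}(v,a)}/(m(L+1)^2)$, computed with $\tilde d$ in place of $d$. This replacement changes the sum by $O(Z^{-1/3})$. The terms of one edge weigh at most $2/m$. So do the terms of one source, by the AM--GM inequality and $\sum_vd_vN_k(v,a)\le1$. Apply Lemma~\ref{lem:sample} with $r=3$, $\iota=Z^6/m$ and $p_*=n^{-1/10}q^2$.
\end{proof}

\subsection{Spread walks}

\begin{lemma}\label{lem:spread}
One pass and small space suffice to compute a number $W^*$ with the following property. If $\kappa\le3\kappa_0$, then with probability at least $0.99-o(1)$ we have $W^*\le\Gc+0.1$, and also $W^*\ge0.9$ in case some $y$ has $\lambda(y)\le L^{-70}$.
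\end{lemma}

\begin{proof}
\emph{Tokens.} Put each source in a set $\mathcal Q$ independently with probability $p=Z/F=Z^{-49}$. With probability $1-o(1)$ we have $|\mathcal Q|\le4pm$. Let $B=2(1+\log D)$, so that $B^{L+1}\le Z^2$. Each $a\in\mathcal Q$ has $FB^{L+1}$ independent \emph{tokens}.

A token starts at $a$ and makes $L+1$ jumps, moving to the opposite half-edge between jumps. To jump from $h$, it picks $s\in\{1,2,4,\dots,D\}$ and then $i\in[2s]$ uniformly. It moves to the $i$-th later half-edge $g$ at the same vertex. The token is \emph{valid} if every jump has a destination and satisfies $s=s(h)$ and $A(g,h)>0$. A valid jump from $h$ to $g$ has probability $A(g,h)/B$. Hence the expected number of valid tokens of $a$ that end at $g$ is $F\mu_L(g,a)$.

Each token has a coin with success probability $q$, and the algorithm runs only the successful tokens. Their expected number is at most $2pm\cdot qFZ^2=2m/Z$. Each takes $O(L\log n)$ bits, including the counters that decide its validity after the pass. This is small space.

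\emph{The statistic.} Take one term for each edge $e=\{u,v\}$ and each pair of valid tokens that end at $u$ and at $v$ and have \emph{different} sources $a$ and $a'$. The term uses the coins of $e$ and of both tokens, and has weight $1/(mZ^2\tilde d_u\tilde d_v)$. For $\sigma\in\{\pm1\}^{\mathcal Q}$, give it the value $-\sigma_a\sigma_{a'}$. Let $\hat W(\sigma)$ be the sampled sum of Lemma~\ref{lem:sample}. We output $W^*=\max_\sigma\hat W(\sigma)$.

For the analysis, call a valid token spread or concentrated according to its endpoint and source. Let $N^{\mathrm{sp}}(v,a)\le1/F$ be the part of $N_L(v,a)$ that comes from spread pairs.

\emph{Concentrated tokens.} Different sources are independent, and $pF=Z$. So the terms with a concentrated token have expected total weight at most $(2+o(1))\kappa$, and sampling preserves this expectation. By Markov's inequality, with probability at least $0.99$ they change $\hat W(\sigma)$ by at most $0.07$, for all $\sigma$ at once.

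\emph{Spread tokens.} For a fixed set $I$ of sources, the number of spread tokens from $I$ that end at $v$ is
\begin{equation}\label{eq:load}
Zd_v\Bigl(\sum_{a\in I}N^{\mathrm{sp}}(v,a)\pm O(Z^{-1/3})\Bigr)
\end{equation}
for all $v$, with probability $1-o(1)$. To see this, apply a Chernoff bound to $\sum_{a\in I\cap\mathcal Q}FN^{\mathrm{sp}}(v,a)$, whose summands lie in $[0,1]$ and whose mean is at most $Z$. Then apply another to the tokens, given $\mathcal Q$.

Let $z^\sigma_v$ be the sum of $\sigma_{\text{source}}/(Zd_v)$ over the spread tokens ending at $v$. By \eqref{eq:load} with $I$ the set of all sources, $\|z^\sigma\|_\infty\le1+o(1)$ for all $\sigma$. The omitted pairs of spread tokens with equal sources would have expected total weight at most
\[
(1+o(1))\,\frac{pF^2}{Z^2}\,\E_{uv}\sum_aN^{\mathrm{sp}}(u,a)N^{\mathrm{sp}}(v,a)=O(1/Z).
\]
So, with probability $1-o(1)$, the terms with two spread tokens sum to $-\ip{z^\sigma}{Pz^\sigma}\pm o(1)$ before sampling, for all $\sigma$.

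Fix $\mathcal Q$ and the tokens. By \eqref{eq:load}, these terms weigh at most $2/m$ for each edge and at most $2/(mZ)$ for each token. Apply Lemma~\ref{lem:sample} with $r=4$, $\iota=Z^6/m$, $p_*=q^4$ and $\xi=1/Z$. The failure probability for one $\sigma$ is at most $2\exp(-mZ^{-40}/4)$, and there are at most $2^{4mZ^{-49}}$ choices of $\sigma$. Altogether, with probability $0.99-o(1)$,
\[
\bigl|\hat W(\sigma)+\ip{z^\sigma}{Pz^\sigma}\bigr|\le0.07+o(1)\qquad\text{for all }\sigma.
\]
This gives $W^*\le\Gc+0.1$.

Finally, suppose $\lambda(y)\le L^{-70}$ and take $\sigma_a=y_a$. Since $L$ is even, a walk that crosses only edges cut by $y$ ends on the side where it began. Apply \eqref{eq:load} to the sources on each side. With (W1), this gives
\[
\ip{z^\sigma}y\ge1-\kappa-2L\lambda(y)-o(1).
\]
Hence $\sum_v\pi_v|z^\sigma_v-y_v|\le\kappa+o(1)$, and $-\ip{z^\sigma}{Pz^\sigma}\ge1-2\kappa-o(1)$. So $W^*\ge0.9$.
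\end{proof}

\subsection{The test}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
Let $\hat S$ and $\hat\kappa$ be the estimates of Lemma~\ref{lem:estS}. Accept if $\hat S\ge L^{-33}$, or if both $\hat\kappa\le2\kappa_0$ and $W^*\ge1/2$. Otherwise reject.

Suppose some $y$ has $\lambda(y)\le L^{-70}$. If $\kappa\ge\kappa_0$, the first condition holds by Lemma~\ref{lem:conc}. If not, the second holds by Lemma~\ref{lem:spread}.

Suppose $\Gc\le L^{-35}$. Then $S\le2L^{-34}$ by Lemma~\ref{lem:conc}, so the first condition fails. If $\hat\kappa\le2\kappa_0$, then $\kappa\le3\kappa_0$, and Lemma~\ref{lem:spread} gives $W^*<1/2$.
\end{proof}

\section{Adversarial-ordering, single-pass lower bound}\label{sec:lb}

Notation is now reset. Let $t=\lfloor(\log n)^{c_1}\rfloor$ for a small constant $c_1>0$, and put
\[
T=t^{100},\qquad b=t^{94},\qquad h=t^{-5},\qquad x=t^{-11},\qquad\gamma=xb/T=t^{-17}.
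\]
The letter $K$ denotes a quantity $2^{t^{O(1)}}$, which may change from line to line. We choose $c_1$ last, so that every such quantity is at most $2^{\sqrt{\log n}}$.

\subsection{Timed graphs}

A \emph{timed graph} has a set of marked vertices and, for each time $i\in[T]$, a matching. Its \emph{items} are its edges and its marks, and a mark is treated as a loop of time $0$. A subgraph is a subset of the items. Vertices without items are ignored. Write $[X]$ for the formal sum of the isomorphism classes of the components of $X$.

We \emph{encode} a timed graph as a stream as follows. Give its vertices uniformly random distinct names in $[n/2]$, and give each $v$ a twin $v'=v+\lfloor n/2\rfloor$.
\begin{itemize}
\item First insert a $b$-regular bipartite graph of \emph{mark arcs}, directed from the marked set $\mathcal S$ to its twins and depending only on $\mathcal S$. Choose it so that any two subsets $I,I'$ of its sides span $b|I||I'|/|\mathcal S|\pm O(\sqrt b\,|\mathcal S|)$ arcs. A union of $b$ random perfect matchings has this property.
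\item Then, for $i=1,\dots,T$, list the edges of time $i$ lexicographically. For each edge $\{u,v\}$, insert $(u,v)$, $(v,u)$, $(u',v')$ and $(v',u')$.
\end{itemize}
The maximum degree is at most $2T+b\le\log n$.

Fix an algorithm with $s\ge\sqrt n$ bits of memory. Let $\acc(X)$ be the probability that it outputs at least $1/4+\gamma/40$ on the encoding of $X$. This depends only on $[X]$.

\subsection{Moves}

Take a timed graph $J$, a time $i$, and $t$ components $C_1,\dots,C_t$ of the subgraph of items of time at most $i$. For $a\in\{0,1\}^t$, obtain $J_a$ from $J$ by deleting the items of each $C_j$ with $a_j=0$. For $e\in\{0,1\}$, let $J^e$ be the disjoint union of the $J_a$ with $\sum_ja_j\equiv e\pmod2$. We call $\pm([J^0]-[J^1])$ a \emph{move} on $J$.

\begin{lemma}\label{lem:move}
Suppose $W$ contains, as components, a separate pool of $2^tN'$ copies of each $C_j$. Suppose also that $W\sqcup J^0\sqcup J^1$ has at most $n/8$ vertices. Then
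\[
|\acc(W\sqcup J^0)-\acc(W\sqcup J^1)|\le2^{-s}+(2C_0s/N')^{t/2}.
\]
\end{lemma}

\begin{proof}
Alice has uniform bits $\chi_{j,\ell}$ for $j\in[t]$ and $\ell\in[N']$. Bob has uniform indices $\ell_1,\dots,\ell_t\in[N']$ and the bit $w\equiv e+t+\sum_j\chi_{j,\ell_j}\pmod 2$. They build a timed graph, using shared randomness for the vertex names and for the algorithm.

For each $(j,\ell)$ there is a \emph{bundle} of $2^{t-1}$ copies of the vertex set of $C_j$, half of kind $0$ and half of kind $1$. Alice places the items of $C_j$ on the copies of kind $\chi_{j,\ell}$.

For each $c\in\{0,1\}^t$ of parity $w$, Bob forms a copy of the vertex set of $J$. For the vertices of $C_j$ he uses an unused copy of kind $c_j$ from bundle $(j,\ell_j)$. For the other vertices he uses one of $2^{t-1}$ public sets, on which Alice has placed the other items of $J$ of time at most $i$. He adds the items of $J$ of time greater than $i$.

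The copy for $c$ is $J_a$ with $a_j\equiv1+c_j+\chi_{j,\ell_j}$, so these copies together form $J^e$. The other bundles supply $2^{t-2}(N'-1)$ of the pooled copies of each $C_j$, whatever Alice's bits are. The rest of $W$ is public. So the result is a uniformly named copy of $W\sqcup J^e$. Alice runs the algorithm through time $i$ and sends its state, and Bob finishes the run.

Fix the shared randomness. The statistical distance between Bob's views for $e=0$ and $e=1$ is the mean of
\[
\bigl|\E\bigl[(-1)^{\sum_j\chi_{j,\ell_j}}\mid\text{state},\ell_1,\dots,\ell_t\bigr]\bigr|.
\]
States of probability below $2^{-2s}$ contribute at most $2^{-s}$. For any other state, \eqref{eq:level} and Cauchy--Schwarz bound the mean over the indices by $(2C_0s/N')^{t/2}$.
\end{proof}

\subsection{From moves to local statistics}

Let $r$ be a sufficiently large constant multiple of $tT^2$. Consider the infinite tree in which every vertex has one edge of each time. A \emph{pattern} is a set of fewer than $t$ of its vertices within distance $r$ of the root.

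Call a vertex of $X$ \emph{regular} if its radius-$r$ ball, ignoring marks, is isomorphic to that of the root. Let $n_X(\mathcal P)$ count the regular vertices around which all positions of the pattern $\mathcal P$ are marked.

\begin{lemma}\label{lem:local}
Let $X$ and $Y$ have at most $2n_0$ vertices each. Suppose each has at most $\Lambda$ irregular vertices, and $|n_X(\mathcal P)-n_Y(\mathcal P)|\le\Lambda$ for all patterns. Then there are timed graphs $U_X,U_Y$ with at most $K\Lambda$ vertices such that $[X\sqcup U_X]-[Y\sqcup U_Y]$ is a sum of $(2n_0)^{O(tT)}$ moves on subgraphs of $X$ and $Y$. Here $K$ does not depend on $n_0$.
\end{lemma}

\begin{proof}
Given a timed graph $H$ and a time $i$, order the components of its subgraph of items of time at most $i$. For a set $I$ of these components, obtain $H_I$ by deleting the others. Define the signed sum of subgraphs
\[
\tau_iH=\sum_{|I|<t}\ \sum_{I'\subseteq I}(-1)^{|I\setminus I'|}H_{I'}.
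\]
Without the restriction $|I|<t$, this sum would equal $H$. Grouping the omitted sets by their first $t$ members gives
\[
H-\tau_iH=\sum_{|I|=t}\ \sum_{I'\subseteq I}(-1)^{|I\setminus I'|}H_{I'\cup\{C:\,C>\max I\}}.
\]
Each inner sum is a move. Extend $\tau_i$ and $[\cdot]$ linearly, and put $\Psi(X)=[\tau_T\cdots\tau_0X]$. Then $[X]-\Psi(X)$ is a sum of $(2n_0)^{O(tT)}$ moves. It remains to compare $\Psi(X)$ with $\Psi(Y)$.

The terms of $\Psi(X)$ are indexed by \emph{histories} $(I_i,I_i')_{0\le i\le T}$. Here $I_0$ is a set of marks. For $i\ge1$, $I_i$ is a set of components of the graph formed by $I'_{i-1}$ and all edges of time $i$. Always $|I_i|<t$ and $I_i'\subseteq I_i$. A history contributes each member of $I'_T$, with sign $\prod_i(-1)^{|I_i\setminus I_i'|}$. Its \emph{trace} is the union of all members of all the sets $I_i$.

Histories with disconnected trace cancel. To see this, take such a history and a member of $I'_T$, and let $\mathcal C$ be the component of the trace containing that member. Let $i$ be the last time at which $I_i$ has a member outside $\mathcal C$, and toggle the membership in $I'_i$ of the first such member. If $i<T$, the members of $I_{i+1}$ share no vertex with it, so they remain components. We obtain another history with the same trace and the opposite sign, which still contributes the chosen member. This operation is an involution.

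Call a mark in $I_0$, or a member of $I_i$ that is a single edge of time $i$, a \emph{seed}. By induction on time, every vertex of the trace is within distance $T$ of a seed, inside the trace. There are fewer than $t(T+1)$ seeds. So a connected trace has diameter $O(tT^2)$, and lies in the interior of the radius-$r$ ball around any of its vertices. Each member of each $I_i$ is specified by one of its vertices, given $I'_{i-1}$. Hence at most $K$ connected histories pass through any vertex, and each has at most $K$ vertices.

Divide the contribution of each connected history equally among the vertices of its trace. Around a regular vertex, the possible histories are those of the infinite tree, and a given one occurs exactly when its pattern $I_0$ is marked. So the regular vertices contribute a fixed linear function of the counts $n_X(\mathcal P)$. It follows that the integer coefficients of $\Psi(X)-\Psi(Y)$ have absolute values summing to at most $K\Lambda$. Let $U_Y$ and $U_X$ be its positive and negative parts.
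\end{proof}

\subsection{The hard pair}

\begin{lemma}\label{lem:markov}
Let $d\in\{1,2\}$ and $w,w\pm v\in[0,\frac12]^d$. There is a signed measure $\omega$ on $[0,\frac12]^d$, with $O(t^2)$ atoms and total variation $O(t^4|v|^2)$, such that every polynomial $f$ of degree at most $t$ satisfies
\[
f(w+v)+f(w-v)-2f(w)=\int f\,d\omega.
\]
\end{lemma}

\begin{proof}
By Markov's inequality for polynomials, each partial derivative of $f$ is at most $4t^2\sup|f|$ in absolute value on the box. Applying this twice bounds the left side by $O(t^4|v|^2)\sup|f|$. The Hahn--Banach and Carath\'eodory theorems give $\omega$.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $n_0=2^{t^C}$ for a large constant integer $C$. There are $X$ and $Y$ satisfying the hypotheses of Lemma~\ref{lem:local} with $\Lambda=Kn_0^{3/4}$, where $K$ does not depend on $C$, and with the following property. For every $N\ge1$ and every timed graph $U$ with $o(\gamma Nn_0)$ vertices, the encoding of $NX\sqcup U$ has value at least $1/2+\gamma/17$, and the encoding of $NY\sqcup U$ has value at most $1/4+o(\gamma)$.
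\end{lemma}

\begin{proof}
\emph{Types.} Apply Lemma~\ref{lem:markov} with $d=1$ and $w=v=h$. Write $\omega=\omega_+-\omega_-$, which has total variation $O(h/t)$. With $\delta_\theta$ denoting a point mass, the measures
\[
\psi^+=\delta_0+\delta_{2h}+\omega_-\qquad\text{and}\qquad\psi^-=2\delta_h+\omega_+
\]
have the same moments of orders $0,\dots,t$.

The \emph{type} of a vertex says whether it is marked, and gives it an activity $\theta$. Under the distribution $\nu^\pm$, marked types have measure $x\psi^\pm$, and the remaining mass is unmarked with $\theta=0$. For $a\in[0,\frac12]$, define $\nu_a$ like $\nu^+$, but with the summand $x\delta_0$ of the marked measure replaced by $a\delta_0$. All these distributions have the same mean activity $\alpha=(2+o(1))hx$.

\emph{Random graphs.} In the model $\mathsf R$, vertices have independent types from $\nu^-$. At each time, each vertex is active independently with probability $\theta$. We take a uniformly random maximum matching of the active vertices, and another of the inactive vertices. The model $\mathsf B(a_1,a_2)$ is the bipartite version. It has two equal sides, with types from $\nu_{a_1}$ and $\nu_{a_2}$, and both matchings go between the sides.

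In either model on $k$ vertices, explore the radius-$r$ balls around two random vertices. Except with probability $K/\sqrt k$, this can be coupled with two independent copies of the limiting process on the infinite tree. Indeed, only $K$ vertices are explored, empirical frequencies have mean error $O(k^{-1/2})$, and $\alpha=t^{-O(1)}$. By Chebyshev's inequality, with probability $1-o(t^{-2})$ at most $Kk^{3/4}$ vertices are irregular, and each pattern count is within $Kk^{3/4}$ of $k$ times its limiting probability.

For a pattern $\mathcal P$, let $\mathcal T$ be the smallest subtree containing it. The limiting probability is
\[
\E\Bigl[\ \prod_{v\in\mathcal P}\mathbf 1[v\text{ is marked}]\prod_{uv\in\mathcal T}\Bigl(\frac{\theta_u\theta_v}\alpha+\frac{(1-\theta_u)(1-\theta_v)}{1-\alpha}\Bigr)\Bigr].
\]
Here the types are independent, and in the bipartite model the two distributions alternate from a random starting side. Degrees in $\mathcal T$ are below $t$, so only moments of order below $t$ appear. The probability is therefore the same for $\mathsf R$ and $\mathsf B(x,x)$.

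For $\mathsf B(a_1,a_2)$ it is a symmetric polynomial $f_{\mathcal P}(a_1,a_2)$ of degree below $t$, since only the factors from vertices of $\mathcal P$ depend on $a_1,a_2$. Lemma~\ref{lem:markov} with $w=(x,x)$ and $v=(x,-x)$ now gives a signed measure $\omega'$, of total variation $O(t^4x^2)=o(\gamma)$, such that
\[
f_{\mathcal P}(2x,0)+\int f_{\mathcal P}\,d\omega'_-=f_{\mathcal P}(x,x)+\int f_{\mathcal P}\,d\omega'_+\qquad\text{for all }\mathcal P.
\]
Let $X$ have a \emph{main part} drawn from $\mathsf B(2x,0)$ on $n_0$ vertices. For each atom $(a_1,a_2)$ of $\omega'_-$, of mass $\rho$, add a graph from $\mathsf B(a_1,a_2)$ on $2\lfloor\rho n_0/2\rfloor$ vertices. Define $Y$ in the same way from $\mathsf R$ and $\omega'_+$. With probability $1-o(1)$, the hypotheses of Lemma~\ref{lem:local} hold.

\emph{Values.} In either encoding, let $m_0=(2+o(1))Nn_0T$ count the arcs that come from edges of the main parts. There are $(1+o(1))\gamma m_0$ mark arcs and $o(\gamma)m_0$ other arcs. The main parts contain a $1-o(1)$ fraction of the marks.

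For $X$, take the cut whose source side consists of the first sides of the main parts and the twins of their second sides. It satisfies half of the $m_0$ arcs. The first sides contain a $3/4-o(1)$ fraction of the marks, so it satisfies a $9/16-o(1)$ fraction of the mark arcs. Its value is at least $1/2+\gamma/16-o(\gamma)$.

For $Y$, let $\xi(z)$ be the $\theta$-weighted mean of $z$ over the main part. We claim that, with probability $1-o(1)$, every $z\in\{\pm1\}^{n_0}$ satisfies
\begin{equation}\label{eq:psd}
\E_{uv}z_uz_v\ge\alpha\,\xi(z)^2/2-o(\gamma),
\end{equation}
where the mean is over the edges of the main part.

Let $T_u$ count the times at which $u$ is active. With probability $1-o(1)$, we have $\sum_u|T_u-T\theta_u|\le n_0\sqrt T$ and $\sum_u\theta_u=(1+o(1))\alpha n_0$. Fix such types and activities, and fix $z$. For a random maximum matching of a set $A$, the sum of $z_uz_v$ has mean at least $(\sum_Az)^2/(2|A|)-O(1)$. By Cauchy--Schwarz, the sum over all edges has mean at least
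\[
\frac{(\sum_uT_uz_u)^2}{2\sum_uT_u}-O(T)\ge(1-o(1))\,\alpha\,\xi(z)^2\,\frac{n_0T}2-O(n_0\sqrt T).
\]
By Azuma's inequality, it falls short by more than $O(n_0\sqrt T)$ with probability at most $e^{-n_0}$. A union bound over $z$ proves \eqref{eq:psd}, since $T^{-1/2}=o(\gamma)$.

Now take any cut of the encoding of $NY\sqcup U$. Let $\xi$ and $\xi'$ be its $\theta$-weighted means over all the main parts and over their twins. By \eqref{eq:psd} and convexity, it satisfies at most a fraction $\frac14-\frac\alpha{16}(\xi^2+\xi'^2)+o(\gamma)$ of the $m_0$ arcs.

All but an $o(1)$ fraction of the marks, and of the activity in the main parts, lie on marked main vertices with $\theta=h$. So the means of the cut over $\mathcal S$ and over its twins are $\xi\pm o(1)$ and $\xi'\pm o(1)$. The satisfied fraction of mark arcs is thus at most
\[
\tfrac14(1+\xi)(1-\xi')+o(1)\le\tfrac14+\tfrac12(|\xi|+|\xi'|)+o(1).
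\]
Since $\frac\gamma2|\xi|-\frac\alpha{16}\xi^2\le\gamma^2/\alpha=o(\gamma)$, the value of the cut is at most $1/4+o(\gamma)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

Take $X$ and $Y$ from Lemma~\ref{lem:pair}, with $C$ so large that Lemma~\ref{lem:local} gives $U_X$ and $U_Y$ with $o(\gamma n_0)$ vertices. From now on $K$ may depend on $C$. Put $X'=X\sqcup U_X$ and $Y'=Y\sqcup U_Y$. Then $[X']-[Y']$ is a sum of $M\le K$ moves.

Let $N=\lfloor n/(100n_0)\rfloor$. Let $W$ contain both sides $J^0,J^1$ of each of these moves, together with the pools that Lemma~\ref{lem:move} requires for it. We can take $N'\ge n/K$ and still keep $W$ at $o(\gamma n)$ vertices.

Applying the $M$ moves in turn changes $W\sqcup Y'$ into a graph isomorphic to $W\sqcup X'$. Repeating this $N$ times changes $W\sqcup NY'$ into $W\sqcup NX'$, and the pools are available throughout. By Lemma~\ref{lem:move},
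\[
|\acc(W\sqcup NX')-\acc(W\sqcup NY')|\le NM\bigl(2^{-s}+(2C_0s/N')^{t/2}\bigr).
\]
The right side is $o(1)$ if $s\le N'n^{-3/t}/(2C_0)$.

By Lemma~\ref{lem:pair}, a $1/2$-approximation is at least $1/4+\gamma/34$ on the first graph, and at most $1/4+o(\gamma)$ on the second. So for a correct algorithm the left side is at least $8/10$. Hence $s\ge n^{1-3/t}/K\ge n/2^{(\log n)^{1-c}}$ with $c=c_1/2$. \qed

\end{document}
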